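\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\RP}{\mathbb{RP}}

\begin{document}

\title{Configurations of projective planes without tetrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study configurations of projective planes in $\RP^3$ which have the least possible number of double curves and triple points. We construct such configurations in which no complementary region is a tetrahedron, so that the analog of the triangle move for curves cannot be made anywhere. This disproves the simplex conjecture of Las Vergnas for uniform oriented matroids of rank four, the lowest rank in which it could fail.
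\end{abstract}

By a \emph{plane} we will mean a PL surface in $\RP^3$ which is ambient isotopic to a flat projective plane. A finite family of planes in general position will be called an \emph{arrangement} if any two meet in a single circle and any three meet in a single point. Homology modulo $2$ shows that no general position map homotopic to an arrangement has fewer double curves or triple points. The closure of a component of the complement is a \emph{region}. When there are at least four planes, each region is a ball with at most one face on each plane, and we call it a \emph{tetrahedron} if it has exactly four faces. A tetrahedron allows a move, in which one face is pushed through the opposite vertex to give another arrangement.

Hass and Scott \cite{HS2} asked how many configurations a homotopy class can have, both for curves on surfaces and for surfaces in $3$--manifolds. For curves, one passes between minimal configurations by pushing edges across triangles \cite{HS1,P}. An example of Casson in \cite{HS2} shows that surfaces are harder to rearrange. We are interested in whether a minimal configuration of planes must admit any move at all. Levi \cite{Le} showed that the analogous configurations of curves in $\RP^2$ always contain triangles, and Shannon \cite{S} showed that $n$ flat planes bound at least $n$ tetrahedra. Las Vergnas \cite{LV} conjectured in 1980 that a simplicial region always exists, in every dimension and without assuming general position. Richter-Gebert \cite{RG} found arrangements of $4n$ planes with only $3n+1$ tetrahedra, and an arrangement in which one plane carries no face of a tetrahedron. See also \cite{BR,H}. Liu \cite{Li} showed that the moves need not connect two arrangements if the intersections with one plane are held fixed. Gu and Knauer \cite{GK} recently disproved the conjecture by an example in dimension six which is not in general position, and asked whether there is one in general position. Our main result gives such examples in dimension three.

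\begin{thm}\label{main}
For infinitely many $n$, there is an arrangement of $n$ planes in $\RP^3$ in which no region is a tetrahedron.
\end{thm}

The pre-image of an arrangement in $S^3$ is a simple arrangement of pseudospheres \cite[Chapter 5]{B}. Thus Theorem \ref{main} gives uniform oriented matroids of rank four with no simplicial tope. These admit no mutation, so the conjecture of Cordovil and Las Vergnas that mutations connect all uniform oriented matroids of a given rank and size \cite{RS} also fails in rank four. Gu and Knauer disproved that conjecture in higher ranks.

Our only operation is to replace a plane by a thin stack of planes. We show that this creates no tetrahedra if the other planes cut the given one in a suitable pattern. We then produce exponentially many such patterns in an arrangement which has only polynomially many tetrahedra. Finally we show that six patterns suffice to destroy one tetrahedron.

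\medskip

We begin with some notation. A \emph{line} in a plane $P$ is a one-sided simple closed curve. A family of lines in general position, any two of which cross once, will be called a family of \emph{walls}. It divides $P$ into vertices, edges and cells. For example, the other planes of an arrangement cut $P$ in a family of walls.

A \emph{diagram} is a family of arcs in general position, called wires, which run monotonically from left to right across a rectangle, any two crossing exactly once. Let $Y$ be a family of walls, let $\sigma$ be a further line crossing each of them once, and let $o$ be a point of $\sigma$ on no wall. If we remove a small disc about $o$ and cut the resulting M\"obius band along $\sigma$, then $Y$ becomes a diagram. A second such line through $o$ can be drawn as a vertical segment. See \cite{G} or \cite[Section 6.3]{B}.

A thin neighborhood of $P$ is a twisted interval bundle, in which the other planes are unions of fibres. A \emph{stack} is a finite family of sections in general position, called \emph{sheets}, such that any two agree over a single line, their \emph{seam}, and any three agree over a single point, their \emph{node}. We regard seams and nodes as lying in $P$. The nodes \emph{of} a seam are those which involve both of its sheets. Seams with no common sheet may cross freely, and such crossings play no role. The sheets over an arc form its \emph{cross-section}. Over a disc we can speak of one sheet being above another, and a stack can be turned upside down. Substituting a very thin stack for one sheet of another stack, in general position, gives a stack.

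If every seam crosses every wall exactly once, then replacing $P$ by the sheets gives a new arrangement. We call such a stack \emph{safe} if it satisfies the following two conditions.
\begin{enumerate}
\item[(1)] If an arc of a seam and arcs of two walls bound a triangle which is crossed by no wall, then the arc contains a node of that seam.
\item[(2)] Leave a node along each of its three seams, in either direction, and stop on each at the first wall or further node. The three stopping points do not all lie on the same wall or the same fourth sheet.
\end{enumerate}

\begin{lem}\label{safe}
Replacing $P$ by a safe stack creates no tetrahedra. It destroys a tetrahedron with a face $\tau$ on $P$ if the outermost sheet on the side of that tetrahedron is not the same over all of $\tau$.
\end{lem}

\begin{proof}
The regions outside the stack correspond to the old regions, with each face on $P$ replaced by one or more faces on the sheets. Any other region has faces on at least two sheets. If it were a tetrahedron with exactly two such faces, its projection would contradict (1). If it had three or four such faces, it would have a vertex over a node, and the opposite face would contradict (2).
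\end{proof}

\begin{lem}\label{movie}
Every diagram $X$ is a cross-section of a stack whose seams run monotonically round a M\"obius band.
\end{lem}

\begin{proof}
Let $X^*$ be $X$ rotated through $\pi$. It suffices to pass from $X$ to $X^*$ by isotopy and triangle moves, moving each triple of wires exactly once. For the ends of this movie can be glued by the rotation.

Let $w$ be the wire which starts at the top. If other wires cross to the right of $w$, the first such crossing forms an empty triangle with $w$. Thus we can push $w$ to the right of all other crossings. Next we rotate the remaining diagram, by induction. Finally we undo the moves which push $w$ to the right in $X^*$. The crossings to the right of $w$ in $X^*$ are those which were to its left in $X$, so each triple is moved once.
\end{proof}

To construct safe stacks, we will choose the walls and the seams together. A \emph{bundle} is a thin band about a line, along which some seams and walls run side by side. The nearest walls of the bundle on the two sides of a seam are its \emph{guards}, and the strip between them is its \emph{corridor}. Where all the seams of a bundle lie in one corridor, we say that it forms a \emph{lens}. We describe a bundle by listing its strands from top to bottom, and changing the list by a sequence of moves. The moves occupy disjoint stretches of the bundle, and other bundles cross between these stretches. A wall makes a \emph{passage} across a seam if, within one such stretch, it crosses one guard, the seam and the other guard, and no other wall in between. A wall which crosses the whole bundle transversally also counts as making a passage.

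\begin{example}\label{model}
A node with six guards.
\end{example}

Let $f_1,f_2,f_3$ be pairwise independent linear functions on $\mathbb{R}^2$ with sum zero. Take seams $\lambda_i=\{f_i=0\}$, and give $\lambda_i$ the \emph{near guard} $f_i=1$ and the \emph{far guard} $f_i=-3$. Along $\lambda_1$ one meets the walls
\[
f_2=-3,\qquad f_3=1,\qquad f_2=1,\qquad f_3=-3.
\]
The first and last make passages, and the node lies between the other two. The same holds for $\lambda_2$ and $\lambda_3$. We call this picture a \emph{model}. It can be placed at any node where each of the three seams is alone in its corridor. By changing the signs of the $f_i$, we can choose on which side of $\lambda_1$ its far guard lies. The three sheets and the three near guards form the configuration of six planes used by Liu \cite{Li}.

Now suppose that there is another wall $w'$ along $f_1=-4$. Let the far guard $w$ of $\lambda_1$ leave its line at the point $(f_1,f_2,f_3)=(-3,\,3.5,\,-0.5)$, run straight to $(1.5,\,1.25,\,-2.75)$, and then continue along $f_1=1.5$. It crosses $\lambda_1$ between the walls $f_2=1$ and $f_3=-3$, and then crosses the near guard $g$. The effect on the bundle of $\lambda_1$ is
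\[
(w',w,\lambda_1,g)\longrightarrow (w',\lambda_1,g,w).
\]
We call this move, or its mirror image, an \emph{exchange}. A model will contain at most one exchange.

\begin{lem}\label{local}
Suppose that every crossing of a wall with a seam is a passage or belongs to a model. Then condition (1) holds, and condition (2) holds at the nodes of the models.
\end{lem}

\begin{proof}
If walls $c$ and $c'$ bound a triangle with a seam as in (1), then they cross the seam consecutively, and $c\cap c'$ is the next vertex along each of them. They cannot both make passages, as each would then be a guard during the passage of the other, and they would cross twice.

The outermost crossings in a model are passages, so it remains to look inside a model. The two near guards which cross a seam enclose its node. At any other crossing, the two adjacent vertices along the wall lie on walls other than those crossing the seam just before and just after it. This is clear for the passages. In an exchange, the vertices of $w$ adjacent to its crossings with $\lambda_1$ and $\lambda_3$ lie on $f_3=1$ and $f_1=1$. Its neighbors along $\lambda_1$ are $f_2=1$ and $f_3=-3$, and its neighbors along $\lambda_3$ are $f_2=1$ and $w'$. This proves (1).

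For (2), the six arcs leaving the node end on the near guards, and each near guard ends only two of them.
\end{proof}

The next lemma allows seams to leave a common corridor and return to it.

\begin{lem}\label{block}
Given $k$ parallel seams, there is a stretch of bundle with $6k$ walls, called a \emph{block}, with the following properties.

It begins and ends with a lens. Each wall crosses each seam once, by a passage or an exchange, and any two walls cross at most once. The corridor is first split repeatedly until each seam is alone. There follow three stages, in each of which every seam undergoes one exchange, and then the corridors are merged again. The positions of the first splitting and the last merging can be prescribed.

The same holds if two prescribed adjacent seams are to cross in a model. In this case the second stage is carried out in two parts, one before and one after the crossing.
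\end{lem}

\begin{proof}
Each wall will either \emph{descend}, starting above the seams and finishing below them, or \emph{ascend}. Walls wait outside until they are brought in. A descending wall will only cross an ascending one downwards, so they cross at most once.

\emph{Step 1.} Bring in a descending wall as upper guard and an ascending wall as lower guard. To split a corridor containing two groups of seams $\Lambda_1$ and $\Lambda_2$, with guards $t$ and $w$, bring a new descending wall $u$ to just above $t$ and a new ascending wall $v$ to just below $w$. They make passages across any corridors on their way. Then make the move
\[
(u,t,\Lambda_1,\Lambda_2,w,v)\longrightarrow(t,\Lambda_1,v,u,\Lambda_2,w).
\]
This is a passage of $u$ across $\Lambda_1$ with guards $t$ and $v$, and of $v$ across $\Lambda_2$ with guards $u$ and $w$. Repeat until each seam is alone.

\emph{Step 2.} For each seam, bring a new ascending wall through its corridor, to lie just above the upper guard. Then exchange the upper guard. Now all the guards are ascending. Move all the descending walls out to the bottom, keeping their order.

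\emph{Step 3.} Working upwards from the lowest seam, bring in two descending walls for each seam. The first passes through the corridor and stops just below it. The second crosses only the upper guard, and becomes the new upper guard. Then exchange the lower guard. Now all the guards are descending. Move all the ascending walls out to the top, keeping their order.

\emph{Steps 4 and 5.} Perform the left-to-right mirror images of Steps 2 and 1, in this order. These use $k$ new ascending walls, and end in a lens.

Two walls of the same kind cross only while one of them is being brought in during Steps 1 and 2, or taken out during Steps 4 and 5. A wall being brought in crosses only walls brought in earlier, and the mirror statement holds for walls being taken out. No wall takes part in both processes. Hence no two walls cross twice.

Finally, suppose that the seam $A$ is to cross the seam $B$ just below it. In Step 3, first bring in the walls and make the exchanges only for $A$ and the seams below $B$. Now $A$ has descending guards, $B$ has ascending guards, and no strand lies between their corridors. Let the two corridors cross. Then treat $B$ and the seams above it, and move out the ascending walls. Every wall still moves in one direction only, and no further walls of the same kind have crossed.
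\end{proof}

Blocks can be joined end to end, with new walls for each. To close up a bundle round a M\"obius band, we finish in a lens by crossing all pairs of walls which have not yet crossed. Such pairs lie on the same side of the seams. Any two walls of the bundle then cross exactly once, and each wall crosses each seam exactly once.

We can now show that any diagram occurs in a safe stack, with no walls passing between its crossings.

\begin{prop}\label{kit}
Let a diagram $X$ be cut by a vertical segment into $X_1$ and $X_2$, where $X_2$ is allowed to have no crossings. There are a family of walls, a line $\sigma$, a point $o\in\sigma$ and a safe stack, whose sheets are divided into \emph{old} and \emph{new} sheets, such that:
\begin{enumerate}
\item[(a)] Regarded as an extra wall, $\sigma$ makes a passage across each seam. No cell containing a node meets $\sigma$, and the cell containing $o$ meets no seam.
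\item[(b)] Follow $\sigma$ from $o$ back to $o$. The new sheets start below the old ones. The first crossings in the cross-section are crossings of old sheets forming $X_1$, and the last are crossings of old sheets forming $X_2$. Each of these two groups lies between two consecutive walls, with no other crossing between those walls. Each new sheet crosses all the old sheets consecutively, between two consecutive walls.
\end{enumerate}
\end{prop}

We call these data a \emph{kit} for $X_1X_2$, or simply for $X$ if $X_2$ has no crossings. Cutting along $\sigma$ turns its walls into the \emph{wall diagram} of the kit. Exchanges need nodes, and the following claim will supply them.

\begin{claim}\label{engine}
For each $p$, there is a stack with $O(p)$ sheets, whose seams run monotonically round a M\"obius band, and there are $p$ cross-cuts of the band, with the following property. Between any two consecutive cross-cuts, we can assign to each seam four of its nodes, so that no node is assigned twice.
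\end{claim}

\begin{proof}
Use coordinates $(x,\theta)$, with $(x,\theta)$ identified with $(-x,\theta+\pi)$. For $\alpha=j\pi/(N+1)$, $1\le j\le N$, take the sheet
\[
z_\alpha=x\cot\alpha+\frac{\cos(3\alpha-\theta)}{\sin\alpha}.
\]
These are linear in $x$, $\cos\theta$ and $\sin\theta$, and each seam is a graph over $\theta$. The equation $z_\alpha=z$ is a cubic in $e^{2i\alpha}$, whose roots have product $-e^{2i\theta}$. So no four sheets meet, and the node of the sheets $\alpha,\beta,\gamma$ has $\theta\equiv\alpha+\beta+\gamma+\pi/2$ modulo $\pi$. Thus the nodes of each seam occupy all but three of $N+1$ equally spaced positions. If $N$ is a large enough multiple of $p$, each seam has at least twelve nodes between consecutive equally spaced cross-cuts. As a node lies on only three seams, Hall's marriage theorem gives the assignment. Finally, perturb slightly into general position.
\end{proof}

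We call this stack an \emph{engine}. Outside its band the sheets have a fixed order, and we let $O$ denote one of the two outermost sheets.

\begin{proof}[Proof of Proposition \ref{kit}]
Apply Lemma \ref{movie} to the diagram consisting of $X_2$, turned upside down, followed by $X_1$. This gives the old sheets. We put their seams into a bundle along a line $L$, made of a sequence of blocks. The seams are parallel in the blocks, and all their crossings take place in the lenses, with at most one node in each lens. If a lens contains a node, we choose the last merging before it, and the first splitting after it, to separate the two outer seams of that node.

Let $\sigma$ cross this bundle at the given cross-section, just after the first splitting of a block. We choose this splitting to separate the seams of $X_2$ from those of $X_1$, and put $o$ between the two corridors. If $X_2$ has no crossings, let $\sigma$ cross a lens in which no seams cross, and put $o$ just outside the bundle.

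Through each stage of each block on $L$, draw a line transverse to $L$. Choose these lines in general position and missing $o$, and place an engine in a thin band about each. Taking the engines one at a time, substitute the stack built so far for the sheet $O$ of the next engine. We first turn the engine so that $O$ is on top at $o$. This defines the stack, and it remains to choose the rest of the walls.

Each seam of an engine now becomes a bundle. If it joined $O$ to a sheet $x$, the bundle contains one seam for each sheet of the earlier stack, and we call it the \emph{bundle of $x$}. Its seams are parallel, except that two adjacent ones cross wherever an earlier seam crosses the engine. The crossing point is a node of the earlier seam. Every other bundle of the engine contains a single seam.

Mark the places where the engine is crossed by $\sigma$, by each other engine, and by each old seam. We spread out the bundle along $L$, keeping its walls close to its seams, so that the old seams give separate marks. We choose the engine so that the marks are the cross-cuts of Claim \ref{engine}. Now fill each bundle of the engine with blocks, so that it forms a lens at every mark, with one exception. We fix one sheet $x\neq O$, and at the mark of each old seam we let the bundle of $x$ be in the middle of a block with a crossing, as at the end of Lemma \ref{block}.

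All merging and splitting is done between consecutive nodes of the engine. So wherever three bundles meet at a node of the engine, each of their seams is alone in its corridor, and we put a model at each of the resulting nodes of the stack. Every seam of the three bundles has at least one of these nodes. Hence a bundle can carry out a stage, or part of a stage, at any node of the engine assigned to it. At most four such nodes are needed between consecutive marks. We also put a model at the node where an old seam crosses the bundle of $x$, and use it for the exchange of that old seam. All corridors are taken so thin that every remaining crossing of two bundles consists of passages.

Any two bundles cross once. So any two walls cross once, and each wall crosses each seam once. Lemma \ref{local} gives (1), and gives (2) except at two kinds of node.

The first kind occurs where an earlier seam crosses the bundle of a sheet in a lens. The two arcs along the earlier seam end on the guards of that lens. The other two seams meet the guards of the earlier seam before they leave the lens, so their arcs do not end on the guards of the lens. Thus (2) holds.

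The second kind is a node of three old sheets. The arcs leaving to the left end on walls of the last merging, and those leaving to the right end on walls of the first splitting. These walls are distinct. On each side, the two outer seams end on different walls, by our choice of merging and splitting. Thus (2) holds here too.

Properties (a) and (b) follow from the position of $\sigma$, as it crosses every bundle of every engine in a lens.
\end{proof}

We will need two variations on this construction. In the first, one family of walls carries many different stacks.

\begin{lem}\label{lanes}
Fix a diagram $X$. For each $M$, there are a family of walls whose size is bounded by a polynomial in $M$, lines $\sigma_1,\dots,\sigma_M$ through a point $o$, and a safe stack $S_\beta$ for each $\beta\in\{0,1\}^M$, with the following properties.

Each $S_\beta$ satisfies (a) for every $\sigma_j$. Over $\sigma_j$, the crossings of the old sheets form $X$ and lie between two consecutive walls, with no other crossing between those walls. Each new sheet crosses all the old ones consecutively, between two consecutive walls. If $\beta_j\neq\beta'_j$, then no arc of $\sigma_j$ between consecutive walls meets seams of both $S_\beta$ and $S_{\beta'}$.
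\end{lem}

\begin{proof}
We repeat the construction, with $o$ lying off $L$ and off the engines. Draw the lines $\sigma_j$, and between each consecutive pair draw another line through $o$, which we call a junction. Treat all these lines as marks. Put all the crossings of old seams between $\sigma_M$ and the next junction.

In each sector between consecutive junctions, take two copies of the seams, numbered $0$ and $1$. The second is obtained by displacing the seams across their bands, so that each bundle contains the seams of copy $0$ on one side and those of copy $1$ on the other. Each copy is given its own models, its own lenses for the nodes of old sheets, and its own marks for the old seams. The blocks are built for the seams of both copies together. At a junction every bundle forms a lens, in which we let the two copies coincide. Along $\sigma_j$ every bundle has just undergone the first splitting of a block, and we choose this to separate the two copies.

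Let $S_\beta$ use copy $\beta_j$ in the sector containing $\sigma_j$. Its seams follow a single copy through each block and each model, so it is safe as before. There are $O(M)$ blocks on $L$ and $O(M)$ engines. Each engine has $O(M)$ marks and $O(M)$ sheets. Hence the numbers of bundles, of blocks in a bundle and of seams in a bundle are all polynomially bounded, and so is the number of walls.
\end{proof}

The second variation allows a seam to cross a thin band of walls at a shallow angle.

\begin{lem}\label{device}
Let $1\le i<k$. There are a diagram $D$, cut into two parts $D_1$ and $D_2$, and an arc $\lambda$ which runs from above the wires at the left of $D_1$ to below them at the right of $D_2$, crossing each wire once, with the following property.

Suppose that $D$ is drawn in a M\"obius band, and its wires continue in parallel round the rest of the band. Suppose that the other walls cross these wires in disjoint arcs outside $D_1$ and $D_2$, with at least one arc at each end of $D$ and one between the two parts. Let $S$ be a stack of $k$ sheets whose only seam over $D$ is $\lambda$, joining the sheets in positions $i$ and $i+1$. Suppose that any other seam of $S$ meets the band in a single arc outside $D$, lying between two of the transverse walls.

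Then we can add sheets to $S$, whose number is independent of $S$ and whose seams lie between the wires, so that conditions (1) and (2) hold along the new seams, at the new nodes, and along $\lambda$ between the arcs at the two ends of $D$. The new sheets lie below the old ones where $\lambda$ enters $D_1$. Outside $D$ each new seam runs between two wires.
\end{lem}

\begin{proof}
Carry out the construction of Proposition \ref{kit} with $k$ old sheets, where the bundle along $L$ consists of a single seam $\lambda$ and a single block. Every engine forms lenses at $\sigma$. So nothing in the construction depends on how the old sheets are permuted there, and we may allow further seams of the old stack which run parallel to $\sigma$. If each of these lies between two walls parallel to $\sigma$, its nodes are of the first kind considered in that proof, and satisfy (2).

This time we take $o$ to be the point where $\sigma$ crosses a guard $u$ of $\lambda$. Remove a disc about $o$ and cut along $\sigma$. The walls other than $u$ become the diagram $D$, and $u$ becomes a vertical segment which cuts it into $D_1$ and $D_2$. The only seam which meets a cell at $o$ is $\lambda$, and it joins two opposite corners of the rectangle.

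In the situation of the lemma, the arcs between $D_1$ and $D_2$ are parallel copies of $u$, and the other transverse arcs are parallel copies of $\sigma$. Replacing a wall by parallel copies only inserts quadrilaterals, and so preserves (1) and (2). The first and last walls to cross $\lambda$ make passages, whose guards are wires or $u$. So they form no triangles with the arcs at the ends of $D$.
\end{proof}

Now we return to three dimensions. Let $\rho$ be a set of planes of an arrangement, and let $Q$ be another plane. We will say that $\rho$ \emph{displays} a diagram $X$ on $Q$ if the lines which $\rho$ cuts on $Q$ lie in a M\"obius band, the other walls cross this band in disjoint arcs, and the crossings of the lines of $\rho$ all lie between two consecutive arcs and form $X$.

Suppose that $\rho$ displays the wall diagram of a kit on a plane $R$. We can transfer the stack of the kit to this band, with the transverse arcs parallel to $\sigma$, and extend it over the complementary disc without further seams. By (a) the resulting stack is safe. We say that replacing $R$ by this stack \emph{uses} $\rho$. Every plane outside $\rho$ crosses the band parallel to $\sigma$, so it meets the stack in the cross-section described in (b). In particular, if the kit is a kit for $X$, then its old sheets display $X$ on all these planes.

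\begin{lem}\label{persist}
Suppose that $\rho$ displays $X$ on $Q$, and that a plane $R\notin\rho$ is replaced by a sufficiently thin stack. Suppose that every edge in $R$ which meets a seam has an end on a plane outside $\rho$, and that every cell containing a node has at least three sides on planes outside $\rho$. Then $\rho$ still displays $X$ on $Q$ if $Q\neq R$, and displays $X$ on every sheet if $Q=R$.
\end{lem}

\begin{proof}
If $Q\neq R$, the line $Q\cap R$ is replaced by lines which cross one another only near the points where it meets seams. None of these points lies on an edge joining two lines of $\rho$. So the new lines cross the band of $\rho$ in parallel arcs.

If $Q=R$, the walls on a sheet are the old walls and the seams of that sheet. A seam meets no edge of a transverse arc between two lines of $\rho$, and no edge joining two crossings of $X$. Hence it crosses the band parallel to one of the transverse arcs. A cell between lines of $\rho$ has at most two sides outside $\rho$, so contains no node. Hence two seams of one sheet do not cross there.
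\end{proof}

By (a), the hypothesis of this lemma holds whenever the replacement uses a set of planes disjoint from $\rho$.

Next we produce many displays at little cost.

\begin{prop}\label{many}
Let $Z_1,\dots,Z_6$ be diagrams. For each $d$ there is an arrangement with a distinguished set of planes, called \emph{original}, such that the following hold.

The number of tetrahedra is bounded by a polynomial in $d$, and each has at least three faces on original planes. There are $2^d$ disjoint sets of non-original planes, divided into twelve classes of size at least $\lfloor 2^d/12\rfloor$. For each original plane $a$ and each $t$, there is a class all of whose members display $Z_t$ on $a$.
\end{prop}

\begin{proof}
Take $d+12$ flat lines in general position in a plane $F$, with thin bands $B_1,\dots,B_d$, $C_1,\dots,C_{12}$ about them. In each band draw the walls of Lemma \ref{lanes}, with $M=d+11$ and with a disc about $o$ removed. Use the diagram with two wires in each $B_j$, and use $Z_t$ in $C_t$ and $C_{t+6}$. Arrange that each of the other bands crosses the given one along a thin neighborhood of one of the arcs $\sigma_j$. This gives a family of walls in $F$ of polynomial size.

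There is an arrangement consisting of $F$ and one plane for each of these walls. To obtain it, take a second plane, and replace it by the stack which Lemma \ref{movie} gives for a diagram of the walls, with that cross-section lying on $F$. The sheets are our original planes. The arrangement has polynomially many regions.

We now carry out $d$ rounds of replacements, starting with $F$. Before round $j$ there is a plane $Q_\gamma$ for each $\gamma\in\{0,1\}^{j-1}$. We replace it by a stack $S_\beta$ in the band $B_j$, where the entry of $\beta$ for the arc along which $B_i$ crosses is $\gamma_i$, for $i<j$, and the other entries are $0$. Its two old sheets become $Q_{\gamma0}$ and $Q_{\gamma1}$. In one final round, we divide the $2^d$ planes $Q_\gamma$ evenly into twelve classes, and replace those of class $t$ by stacks in $C_t$, choosing $\beta$ by the same rule. Each replacement is much thinner than the ones before it.

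We claim that each stack is safe. Apart from the original planes, the walls on $Q_\gamma$ come from the other sheets near $F$. They run along the earlier bands $B_i$, and cross the current band parallel to the corresponding arcs $\sigma$. Two of them cross inside the current band only if they are sheets of a stack which has already replaced some $Q_{\gamma'}$, using the same band. Let $i$ be the first position at which $\gamma$ and $\gamma'$ differ. Then $Q_\gamma$ and $Q_{\gamma'}$ meet along $B_i$, so these crossings lie next to the arc belonging to $B_i$. As $\gamma_i\neq\gamma'_i$, Lemma \ref{lanes} shows that they lie outside the corridors of our seams. Hence all the additional walls make passages. They meet no cell containing a node, so the stack is safe. By Lemma \ref{safe}, no tetrahedra are created, and each tetrahedron has at most one face on a non-original plane.

The old sheets of the final stacks are the required $2^d$ sets. Consider one such set, constructed in $C_t$, and an original plane $a$ whose line on $F$ lies in another band. This line crosses $C_t$ parallel to an arc $\sigma$. So the old sheets cross one another on $a$ in the prescribed diagram, between two consecutive original planes. The new sheets of the same stack cross them in disjoint arcs away from this diagram. Any other sheet crosses them only near a point where $a\cap F$ meets a seam from an earlier round. Such points are not in $C_t$, because there $a\cap F$ either misses the earlier bands or runs parallel to their seams. By thinness, these sheets also cross in disjoint arcs. Thus the set displays its diagram on $a$. As $a\cap F$ lies in at most one of $C_t$ and $C_{t+6}$, the result follows.
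\end{proof}

The last ingredient is a way of destroying a tetrahedron.

\begin{prop}\label{kill}
There are diagrams $Z_1,\dots,Z_6$ with the following property. Let $\Delta$ be a tetrahedron with faces on planes $P$, $a$, $b$ and $c$. Suppose that there are six disjoint sets of planes, containing none of these four, which display $Z_1$ and $Z_2$ on $a$, $Z_3$ and $Z_4$ on $b$, and $Z_5$ and $Z_6$ on $c$.

Then $\Delta$ can be destroyed by safe replacements of these four planes and their sheets. Every one of these replacements satisfies the hypothesis of Lemma \ref{persist}, for any set $\rho$ of planes of the given arrangement which is disjoint from the six sets and the four planes.
\end{prop}

\begin{proof}
Let $\tau$ be the triangular face of $\Delta$ on $P$. We first describe a pattern of walls about $\tau$. Next we construct a safe stack over this pattern. Finally we show how to produce the pattern.

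Each of the lines $a$, $b$ and $c$ on $P$ will be replaced by a thin band of lines. Draw the side $a$ of $\tau$ horizontally, with $\tau$ above it and its corner with $b$ on the right. Just beyond this corner, the uppermost lines of the band of $a$ form the following diagram. The top wire $e$ descends across all the wires of a diagram $D$ from Lemma \ref{device}. Then come $D_1$ and $D_2$, with $e$ remaining below them. Just beyond the corner with $c$, the line $e$ is itself replaced by the wires of a second such diagram $D'$, read from right to left. Elsewhere $e$ stands for these wires running in parallel, together with the auxiliary lines of $D'$ which we now describe.

Each of the two diagrams is accompanied by auxiliary lines. These start below its wires at the end nearer to $\tau$, cross all of them between the two parts of the diagram, and finish above them. For the first diagram, the wires so crossed include $e$. Each of the diagrams lies within the band of the transverse side, $b$ or $c$, whose lines cross at both ends of it and between its two parts. The remaining lines of the band of $a$ lie further from $\tau$, and the diagrams of the sides $b$ and $c$ lie among these remaining lines. All other walls cross the two diagrams' wires, auxiliary lines included, in disjoint arcs away from the corners. The same description holds for the other two sides.

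Define a line $\lambda_a$ as follows. It crosses $\tau$ from the side $c$ to the side $b$, and continues in both directions just above the band of $a$. At the right it passes through $D$, and at the left through $D'$, following the arcs of Lemma \ref{device}. On leaving either diagram it lies between the wires of $D$ and the lines making up $e$. It stays between these round the rest of the band, and so closes up. It crosses every wall once. Define $\lambda_b$ and $\lambda_c$ in the same way, so that the three lines meet at one point of $\tau$, and each cuts off the opposite corner. They are the seams of a stack of three sheets.

Now enlarge this stack by applying Lemma \ref{device} to each of the six diagrams in turn. At each application, one of $\lambda_a,\lambda_b,\lambda_c$ passes through the diagram. Every other seam constructed so far crosses its band once, between two transverse walls. This happens over a side of $\tau$, or near a corner, or where $e$ descends across $D$. The numbers $k$ and $i$ at each application depend only on the relative positions of the six bands. So the six diagrams can be fixed in advance, independently of $\Delta$.

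The final stack is safe. Lemma \ref{device} deals with all the added seams and nodes, and with the arcs of $\lambda_a,\lambda_b,\lambda_c$ inside the diagrams. Away from $\tau$ and the diagrams, these three seams have guards, and are crossed only by passages. Consider the part of $\lambda_a$ between $D'$ and $D$. Its arc in $\tau$ contains the node of the first three sheets. If a line from the band of $b$ crosses this part, its two adjacent vertices lie on the sides $a$ and $c$ of $\tau$ or their continuations. So it forms no triangle with the next such line. The same holds for lines from the band of $c$, and this proves (1). Each side of $\tau$ ends only two of the six arcs leaving the node in $\tau$, which proves (2) there.

Over $\tau$, all the added sheets lie below the first three. We turn the stack so that its top faces $\Delta$. Then three different sheets are outermost over $\tau$, and $\Delta$ is destroyed by Lemma \ref{safe}.

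It remains to produce the pattern. Consider the diagram required on the side $a$ at its corner with $b$, cut into two parts between $D_1$ and $D_2$. Let $K$ be a kit for this cut diagram, and let $K'$ be a kit for the wall diagram of $K$. The wall diagram of $K'$ is one of the two diagrams $Z_t$ to be displayed on $b$. The other five are defined in the same way.

Use the given set of planes to replace $b$ by the stack of $K'$, turned so that its new sheets face $\Delta$. Its old sheets form a set $\rho(a,b)$ which displays the wall diagram of $K$ on $a$. The face of $\Delta$ now lies on a new sheet, which we rename $b$. We may draw the wall diagram of $K$ either way up in $K'$. We choose the way for which the plane of $\rho(a,b)$ nearest to $\Delta$ is the first wall of $K$ met by $\sigma$. Carry out all six replacements of this kind. By Lemma \ref{persist}, each leaves the other displays intact.

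Next use $\rho(a,b)$ to replace $a$ by the stack of $K$, turned so that its old sheets face $\Delta$. On $P$, the line $a$ is replaced by the cross-section described in (b), starting from the end nearer to $\tau$. This is the first of our two diagrams, and the new sheets give its auxiliary lines. The face of $\Delta$ now lies on the sheet $e$. By Lemma \ref{persist}, the set $\rho(a,c)$ still displays its diagram on $e$. Use it to replace $e$, which gives the second diagram. Do the same for $b$ and $c$. The sets made from $a$ lie further from $\Delta$ than the sheets of these last replacements of $a$. The crossings on $P$ which come from the first six replacements lie away from the corners of $\tau$. As all the replacements are thin, we obtain the required pattern.

The first twelve replacements use sets disjoint from $\rho$, so they satisfy the hypothesis of Lemma \ref{persist}. In the replacement of $P$, every edge which meets a seam has an end on a sheet created by those twelve replacements, and every cell containing a node has at least three sides on such sheets. So it satisfies the hypothesis too.
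\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{many} to the diagrams of Proposition \ref{kill}. Let $T$ be the number of tetrahedra in the resulting arrangement. As $T$ is bounded by a polynomial in $d$, we have $\lfloor 2^d/12\rfloor\ge 7T$ for all large $d$. Discard those of the $2^d$ sets which contain a face of a tetrahedron. Each tetrahedron has at most one face on a non-original plane, so at least $6T$ sets remain in each class.

We now destroy the tetrahedra one at a time. No tetrahedron is ever created. So every plane which we replace is obtained from a plane which carried a face of one of the $T$ tetrahedra, and no plane of a retained set is replaced. By Lemma \ref{persist}, an unused set which displayed a diagram on an original plane continues to display it on every sheet obtained from that plane. Each remaining tetrahedron has three faces on such planes, and there are enough unused sets to apply Proposition \ref{kill} to it.

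After at most $T$ steps no tetrahedra remain. The final arrangement has at least $2^d$ planes, and $d$ can be taken arbitrarily large. This completes the proof of Theorem \ref{main}.
\end{proof}

\begin{rem}
The arrangements constructed here are enormous, and we have not estimated their size. It would be interesting to know the least number of planes in an arrangement without tetrahedra.
\end{rem}

\end{document}
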